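\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage{thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Odd}{Odd}
\DeclareMathOperator{\size}{size}
\newcommand{\cl}[1]{\mathsf{#1}}

\begin{document}

\title{Separating $\cl{P}$ from $\cl{NP}\cap\cl{coNP}$ \\ in multiparty communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-3em}

\begin{abstract}
A theorem of Aho, Ullman, and Yannakakis says that $\cl{P}=\cl{NP}\cap\cl{coNP}$ for total functions in two-party communication complexity. We prove that this is false in the number-on-forehead model, for every number of players from $3$ to $\Omega(\log n)$. We construct a total function, with $n$ bits on each forehead, whose nondeterministic and co-nondeterministic complexities are both $O(\log n)$, while its randomized communication complexity and the logarithm of its partition number are both $n^{\Omega(1)}$. The gap is the largest possible up to a polynomial.

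In our function two players hold a polynomial-size description of exponentially many instances of a promise problem, and a third player checks the promise on all of them. The description is built from Reed--Solomon codes. The main step shows that it offers no low-rank shortcut to any one instance.

We also settle the corresponding question for decision tree size. A function whose domain is covered by $N$ monochromatic subcubes has a decision tree with $2^{O(\log^2 N)}$ leaves. This removes a factor $\log n$ from the exponent in the bound of Ehrenfeucht and Haussler and matches the known lower bound.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\paragraph{Two-party communication.}
Let $F$ be a total Boolean function whose input is split between two players. Write $D(F)$ for its deterministic communication complexity, $C(F)$ for the least number of monochromatic rectangles that cover its domain, and $\chi(F)$ for the least number that partition it. Aho, Ullman, and Yannakakis \cite{AUY83} proved that
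\begin{equation}
\label{eq:AUY}
\log C(F)\le\log\chi(F)\le D(F)=O\bigl(\log^2 C(F)\bigr).
\end{equation}
Up to an additive constant, $\log C(F)$ is the larger of the nondeterministic and co-nondeterministic complexities of $F$. So \eqref{eq:AUY} says that $\cl{P}=\cl{NP}\cap\cl{coNP}$ for two players.

The exponent in \eqref{eq:AUY} is now well understood. G\"o\"os, Pitassi, and Watson \cite{GPW15} separated $D$ from $\log\chi$ by a power $1.5$. Kothari \cite{Kot15} raised this to $2-o(1)$ (see also \cite{AKK16}), and Pabbaraju \cite{Pab26} obtained a quadratic gap with no lower-order loss when only the $1$-inputs are partitioned. This paper asks whether any polynomial relation survives when there are more than two players.

\paragraph{Number-on-forehead communication.}
In the model of Chandra, Furst, and Lipton \cite{CFL83} there are $k$ players and $k$ inputs of $n$ bits each. Player $i$ sees every input except the $i$th. Cylinder intersections take the place of rectangles, and $C(F)$ and $\chi(F)$ are defined accordingly. We write $R(F)$ for the bounded-error randomized complexity. The classes $\cl{P}_k$, $\cl{BPP}_k$, $\cl{NP}_k$, and so on consist of the families of total functions that have protocols of the corresponding type and of cost $\log^{O(1)}n$.

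Several two-party \emph{separations} have been carried over to this model; see Table~\ref{tab:nof}. To our knowledge it has been open whether the two-party \emph{collapse} carries over, even for $k=3$. The proof of \eqref{eq:AUY} rests on the fact that disjoint rectangles have disjoint rows or disjoint columns, and cylinder intersections have no such property. On the other hand, the hard functions in Table~\ref{tab:nof} come with short certificates on at most one side. We show that the collapse fails.

\begin{restatable}{theorem}{mainthm}
\label{thm:main}
For all large $n$ and all $k$ with $3\le k\le\frac{1}{100}\log n$, there is a total function $F:(\B^n)^k\to\B$ such that
\[
\log C(F)=O(\log n),\qquad R(F)=n^{\Omega(1)},\qquad \log\chi(F)=n^{\Omega(1)}.
\]
In particular, $\cl{NP}_k\cap\cl{coNP}_k\not\subseteq\cl{BPP}_k$ and $\cl{P}_k\ne\cl{NP}_k\cap\cl{coNP}_k$.
\end{restatable}

The function is given explicitly in Section~\ref{sec:nof}. The players can always test the members of a cover one at a time, so $D(F)\le kC(F)$. Theorem~\ref{thm:main} shows that this trivial protocol is optimal up to a polynomial. For three players our function has $R(F)=\Omega\bigl(\sqrt{C(F)}/\log C(F)\bigr)$, with inputs of polynomial length.

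The theorem separates covers from partitions and from communication. It does not separate partitions from communication, and its method cannot, since the bound we prove is also a lower bound on $\log\chi(F)$. We leave open whether $\log\chi(F)=\log^{O(1)}n$ implies $F\in\cl{P}_k$.

\renewcommand{\arraystretch}{1.25}
\begin{table}[t]
\centering
\begin{tabular}{l@{\hskip 4em}l}\toprule
Separation & Reference \\ \midrule
$\cl{coRP}_k\not\subseteq\cl{NP}_k$ & \cite{BDPW10}; explicitly for $k=3$ in \cite{KLM24}\\
$\cl{NP}_k\not\subseteq\cl{BPP}_k$ & \cite{LS09,CA08,DPV09}\\
$\cl{coNP}_k\not\subseteq\cl{MA}_k$ & \cite{GS10}\\
$\cl{NP}_k\cap\cl{coNP}_k\not\subseteq\cl{BPP}_k$ & Theorem~\ref{thm:main}\\ \midrule
\multicolumn{2}{c}{$\cl{NP}_2\cap\cl{coNP}_2=\cl{P}_2$ \cite{AUY83}}\\ \bottomrule
\end{tabular}
\caption{Separations between number-on-forehead classes for $k\ge3$ players.}
\label{tab:nof}
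\end{table}

\paragraph{Decision tree size.}
The opposite extreme is to have $n$ players who each see only their own bit. Protocols are then decision trees, and rectangles become subcubes. For $f:\B^n\to\B$, let $\size(f)$ be the least number of leaves of a decision tree for $f$. Let $N(f)$ be the least number of monochromatic subcubes that cover $\B^n$, which is the sum of the DNF sizes of $f$ and $\neg f$.

Ehrenfeucht and Haussler \cite{EH89} proved that $\log\size(f)=O(\log^2N(f)\cdot\log n)$. Jukna, Razborov, Savick\'y, and Wegener \cite{JRSW99} found functions with $\log\size(f)=\Omega(\log^2N(f))$. Since $n$ can be as large as $N(f)$, these bounds place the exponent between $2$ and $3$. We show that here the analogue of \eqref{eq:AUY} holds with no dependence on the number of players.

\begin{restatable}{theorem}{sizethm}
\label{thm:size}
Every $f:\B^n\to\B$ satisfies $\size(f)\le N^{2+2\ln N}$, where $N=N(f)$.
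\end{restatable}

\section{High-level overview}

\paragraph{A promise that a third player can check.}
We start from a two-party promise problem. The two players share a vector $u\in\B^{2m}$, each coordinate being hidden by a constant-size gadget. They are promised that $u$ has odd weight and that all its ones lie in the same half, and they must say which half. Any one of the ones certifies the answer. Finding the answer is hard, because a polynomial of low degree cannot tell on which side of the zero vector a sparse $u$ lies.

Now give the two players a whole table of such instances, together with an index $z$ written on a third forehead, and ask for the answer to instance $z$. The third player sees the table and can check that \emph{every} entry obeys the promise. This makes the function total without lengthening its certificates. Since he does not see $z$, we expect him to be of no other use. He plays the role that a cheat sheet plays in \cite{ABK16,Kot15}.

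This alone cannot separate any classes. The first player can announce $z$, so a lower bound of $c$ bits needs a table with $2^{\Omega(c)}$ entries. If the table is written out, the lower bound is at most logarithmic in the input length.

\paragraph{Compressing the table.}
We therefore need a short description of a huge table, shared between two players, in which every entry obeys the promise. Our promise set has a quadratic parametrization, so it suffices to let the parameters be functions of $z$ drawn from a linear space whose products stay in a space of small dimension. Low-degree polynomials in the bits of $z$ are the obvious choice. But they are locally correctable, so the players could recover the answer at $z$ from a few other entries where the instance is easy. Raising the degree enough to prevent this makes the description superpolynomially long.

Instead we view $z$ as a univariate polynomial over a field of polynomial size, and use sums of arbitrary functions of a constant number of its values $z(\lambda)$. We call these \emph{Reed--Solomon tables}. The two players hold additive shares of the table, masked by a product of two random tables.

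\paragraph{The lower bound.}
We use the generalized discrepancy method \cite{Kla07,Raz03,She11} in its multiparty form \cite{LS09,CA08}, with a dual witness that is supported inside the promise. The Cauchy--Schwarz inequality removes all players but the first two, as in \cite{BNS92}. What remains is controlled by linear functionals of the shared table. The masks give each functional a rank, and functionals of high rank contribute little.

The main step concerns functionals of low rank. Evaluation at a point has rank one. We show that, as far as any given point is concerned, a functional of low rank behaves like a short sum of evaluations (Lemma~\ref{lem:local}). This lets us resample the instance at that point while controlling the functional, and the dual witness then cancels its contribution exactly.

The idea that a moment matrix of low rank over $\F_2$ behaves like a few points comes from hardness of approximation \cite{KS14,GRT26}. Our argument compares the ranks of Hankel matrices of power sums over $\F_q$ and over $\F_q(X)$. It was suggested by a similar step in Song's reduction for the closest vector problem, as presented in \cite{Gao26}.

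\paragraph{Decision tree size.}
The argument of \cite{EH89} takes a subcube that is large under the uniform distribution and finds in it a variable that is good for one of the two answers. We replace the uniform distribution by a product distribution tailored to the cover. This yields a variable for which the two answers together satisfy Kraft's inequality. Unbalanced branching of a similar kind is used for monotone duality in \cite{FK96}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Communication complexity.}
We follow \cite{KN97}. Logarithms are to base $2$. A \emph{cylinder intersection} in $\X=\X_1\times\dots\times\X_k$ is a set whose indicator function is $\phi_1\cdots\phi_k$, where $\phi_i:\X\to\B$ does not depend on the $i$th input. We identify the set with its indicator. A deterministic protocol of cost $c$ partitions $\X$ into at most $2^c$ cylinder intersections, on each of which its output is constant. Randomized protocols use public coins and err with probability at most $1/3$. Both $F$ and $\neg F$ have nondeterministic protocols of cost $\log C(F)+O(k)$: guess a member of the cover and let each player confirm it.

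\begin{lemma}[Generalized discrepancy]
\label{lem:gd}
Let $F:\X\to\B$ and $\Psi:\X\to\R$. Suppose that $\sum|\Psi|=1$, that $\sum\Psi F\ge\gamma>0$, and that $|\sum\Psi\phi|\le\Delta$ for every cylinder intersection $\phi$. Then
\[
\chi(F)\ge\frac{\gamma}{\Delta}\qquad\text{and}\qquad
R(F)=\Omega\left(\frac{\log(\gamma/2\Delta)}{\log(2/\gamma)}\right).
\]
\end{lemma}
\begin{proof}
The function $F$ is a sum of at most $\chi(F)$ cylinder intersections, which gives the first bound. For the second, repeat an optimal protocol to obtain one of error $\gamma/2$ and cost $c=O(R(F)\log(2/\gamma))$. Its acceptance probability $p$ satisfies $\sum\Psi p\ge\gamma/2$. Also, $p$ is an average of sums of at most $2^c$ cylinder intersections. Hence $2^c\Delta\ge\gamma/2$.
\end{proof}

We use two standard inequalities. All expectations in them are uniform.

\begin{lemma}[Repeated Cauchy--Schwarz \cite{BNS92,Raz00}]
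\label{lem:cs}
Let $Z$ be a finite set, $G:Z^t\to\R$, and let $\phi_1,\dots,\phi_t:Z^t\to\B$, where $\phi_i$ does not depend on its $i$th argument. Then
\[
\Bigl|\E_{z\in Z^t}G(z)\phi_1(z)\cdots\phi_t(z)\Bigr|^{2^t}\le\E_{z^0,z^1\in Z^t}\ \prod_{\eps\in\B^t}G(z_1^{\eps_1},\dots,z_t^{\eps_t}).
\]
\end{lemma}

\begin{lemma}[Lindsey's lemma]
\label{lem:lindsey}
Let $B$ be a bilinear form of rank $s$ on a finite vector space $V$ over $\F_2$. For all $f,f':V\to\R$,
\[
\Bigl|\E_{\alpha,\beta\in V}f(\alpha)f'(\beta)(-1)^{B(\alpha,\beta)}\Bigr|\le2^{-s/2}\,\|f\|_2\,\|f'\|_2,
\qquad\text{where }\|f\|_2^2=\E f^2.
\]
\end{lemma}

Lemma~\ref{lem:lindsey} holds because $(-1)^{B}$ is a Hadamard matrix of order $2^s$ with all rows and columns repeated equally often.

\paragraph{The promise and its dual witness.}
For $m\ge1$, define subsets of $\B^m\times\B^m=\B^{2m}$ by
\[
P_1=\{(v,0^m):|v|\text{ odd}\},\qquad P_0=\{(0^m,v):|v|\text{ odd}\},\qquad P=P_0\cup P_1 .
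\]
Note that $|P|=2^m$. The next lemma is a variant of \v{S}palek's dual polynomial for \textsc{Or} \cite{Spa08}. We take the difference of two copies, so that the zero vector drops out of the support.

\begin{lemma}
\label{lem:dual}
Let $d\ge1$ and $m=(2d-1)^2$. There is a function $\psi:P\to\R$ such that
\begin{enumerate}[label=(\alph*),noitemsep]
\item $\sum_{v\in P}|\psi(v)|=1$ and $\sum_{v\in P_1}\psi(v)\ge1/(4d)$;
\item $\sum_{v\in P}\psi(v)(-1)^{\langle c,v\rangle}=0$ for every $c\in\B^{2m}$ with fewer than $d$ ones.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\in[d]$, put $t_i=(2i-1)^2$ and $\ell_i=\prod_{j\ne i}t_j/(t_j-t_i)$. By Lagrange interpolation, $\sum_i\ell_i\,p(t_i)=p(0)$ for every real polynomial $p$ of degree less than $d$. Since $t_j-t_i=4(j-i)(j+i-1)$,
\[
|\ell_i|=\frac{((2d-1)!!)^2}{4^{d-1}(2i-1)\,(d-i)!\,(d+i-1)!}\le\ell_1=\prod_{j=2}^d\Bigl(1+\frac1{4j(j-1)}\Bigr)\le e^{1/4}<2 .
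\]
For $v\in\B^m$, let $\varphi(v)=\ell_i/\binom m{t_i}$ if $|v|=t_i$, and let $\varphi(v)=0$ if $|v|$ is none of the $t_i$. Suppose $h:\B^m\to\R$ has degree less than $d$. The average of $h$ over the vectors of weight $t$ is a polynomial in $t$ of degree less than $d$, so $\sum_v\varphi(v)h(v)=h(0^m)$.

Define $\psi_0(v,0^m)=\varphi(v)$ and $\psi_0(0^m,v)=-\varphi(v)$ for odd $|v|$. For any $h:\B^{2m}\to\R$ of degree less than $d$ we get $\sum_P\psi_0h=h(0^{2m})-h(0^{2m})=0$. This applies to the characters in (b). Moreover $\sum_{P_1}\psi_0=1$ and $\sum_P|\psi_0|\le4d$. Take $\psi=\psi_0/\sum_P|\psi_0|$.
\end{proof}

\section{Reed--Solomon tables}
\label{sec:tables}

\begin{definition}[Reed--Solomon tables]
\label{def:tables}
Let $q$ be a power of $2$, let $r\ge1$, and let $Z$ be the set of polynomials in $\F_q[X]$ of degree less than $r$. For $a\ge1$, let $V_a$ be the $\F_2$-span of the functions $Z\to\F_2$ of the form
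\[
z\mapsto h\bigl(z(\lambda_1),\dots,z(\lambda_a)\bigr),\qquad \lambda_1,\dots,\lambda_a\in\F_q,\quad h:\F_q^a\to\F_2 .
\]
For $\lambda,v\in\F_q$, let $e_{\lambda,v}\in V_1$ be the indicator function of $z(\lambda)=v$.
\end{definition}

An element of $V_a$ is a function on $q^r$ points. It can nevertheless be specified with $q^{2a}$ bits, by listing one table $h$ for each tuple $(\lambda_1,\dots,\lambda_a)$. We have $V_a\subseteq V_{a+1}$ and $V_a\cdot V_b\subseteq V_{a+b}$. The space $V_1$ contains the constants and is spanned by the $e_{\lambda,v}$. Each $V_a$ is invariant under the translations $z\mapsto z+w$ of $Z$.

For a linear functional $\xi:V_4\to\F_2$, let $\rk(\xi)$ be the rank of the bilinear form $(\alpha,\beta)\mapsto\xi(\alpha\beta)$ on $V_2$. The aim of this section is to understand the functionals of small rank.

Every functional on $V_4$ extends to all functions on $Z$, so it has the form $h\mapsto\sum_{z\in S}h(z)$ for some $S\subseteq Z$. The set $S$ may be huge. We study it through its projections modulo $2$,
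\[
\Odd_\lambda(S)=\bigl\{v\in\F_q:\ \text{the number of $z\in S$ with $z(\lambda)=v$ is odd}\bigr\}.
\]

\begin{lemma}[Sparse projections]
\label{lem:sparse}
Let $S\subseteq Z$ and $s\ge1$, and suppose that $|\Odd_\lambda(S)|\le s$ for every $\lambda\in\F_q$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item The truth value of the statement $0\in\Odd_\lambda(S)$ is the same for all but at most $2rs^2$ values of $\lambda$.
\item If $\Odd_\lambda(S)$ is empty for more than $r(s-1)$ values of $\lambda$, then it is empty for all $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $t\ge0$, the power sum $p_t=\sum_{z\in S}z^t\in\F_q[X]$ has degree at most $rt$. The field has characteristic $2$, so with the convention $0^0=1$,
\begin{equation}
\label{eq:power}
p_t(\lambda)=\sum_{v\in\Odd_\lambda(S)}v^t .
\end{equation}

(a) Consider the matrix $H=(p_{i+j})_{i,j\in[s]}$ over $\F_q[X]$. Let $M_\lambda$ be the matrix with entries $v^i$, whose rows are indexed by $v\in\Odd_\lambda(S)\setminus\{0\}$ and whose columns are indexed by $i\in[s]$. By \eqref{eq:power}, $H(\lambda)=M_\lambda^{\mathsf T}M_\lambda$. The rows of $M_\lambda$ are independent, since they are Vandermonde rows of at most $s$ distinct nonzero elements. So $M_\lambda$ is surjective and $M_\lambda^{\mathsf T}$ is injective, and $H(\lambda)$ has rank exactly $|\Odd_\lambda(S)\setminus\{0\}|$.

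Every minor of $H$ has degree at most $2rs^2$. Hence the rank of $H(\lambda)$ equals the rank of $H$ over $\F_q(X)$ for all but at most $2rs^2$ values of $\lambda$. Finally, $|\Odd_\lambda(S)|\equiv|S|\pmod2$ for every $\lambda$. So the rank of $H(\lambda)$ determines whether $0\in\Odd_\lambda(S)$.

(b) Each of $p_0,\dots,p_{s-1}$ has more than $r(s-1)$ roots and is therefore zero. So for every $\lambda$, the vectors $(1,v,\dots,v^{s-1})$ with $v\in\Odd_\lambda(S)$ sum to zero. There are at most $s$ of them, so they are independent. Hence there are none.
\end{proof}

The function $e_{\lambda,w(\lambda)}$ equals $1$ at $w$ and also on a $1/q$ fraction of $Z$. The next lemma says that for most $\lambda$, a functional of low rank treats it as if it were the indicator of the single point $w$.

\begin{lemma}[Localization]
\label{lem:local}
Let $\xi:V_4\to\F_2$ be linear with $\rk(\xi)=s$, and suppose that $q>2rs^3+rs$. For every $w\in Z$ there are a bit $c\in\F_2$ and a set $E\subseteq\F_q$ of size at most $2rs^3$ such that
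\[
\xi\bigl(e_{\lambda,w(\lambda)}\,h\bigr)=c\cdot h(w)\qquad\text{for all $\lambda\notin E$ and all $h\in V_1$.}
\]
If $s=0$, we can take $c=0$.
\end{lemma}
\begin{proof}
If $s=0$, the left side always vanishes. So let $s\ge1$. After a translation we may assume that $w=0$. Choose $S\subseteq Z$ with $\xi(h)=\sum_{z\in S}h(z)$ for all $h\in V_4$. For $h\in V_1$, let $S_h=\{z\in S:h(z)=1\}$. Then $v\in\Odd_\lambda(S_h)$ if and only if $\xi(e_{\lambda,v}h)=1$.

First, we claim that
\begin{equation}
\label{eq:sparse}
|\Odd_\lambda(S_h)|\le s\qquad\text{for all $\lambda\in\F_q$ and $h\in V_1$.}
\end{equation}
Indeed, for $v,v'\in\Odd_\lambda(S_h)$, the value $\xi(e_{\lambda,v}\cdot e_{\lambda,v'}h)$ is $1$ if $v=v'$ and $0$ otherwise. Both $e_{\lambda,v}$ and $e_{\lambda,v'}h$ lie in $V_2$. So the bilinear form of $\xi$ has an identity submatrix of order $|\Odd_\lambda(S_h)|$, which proves \eqref{eq:sparse}.

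Next, consider the matrix with entries $\xi(e_{\lambda,0}h)$, with rows indexed by $\lambda\in\F_q$ and columns by $h\in V_1$. Its rank is at most $s$, so some set of at most $s$ columns spans all the columns. By \eqref{eq:sparse} and Lemma~\ref{lem:sparse}(a), each of these columns is constant outside a set of at most $2rs^2$ rows. Let $E$ be the union of these sets. Then every column is constant outside $E$. In other words, there is a single linear functional $\eta$ on $V_1$ such that
\begin{equation}
\label{eq:eta}
\xi(e_{\lambda,0}\,h)=\eta(h)\qquad\text{for all $\lambda\notin E$ and $h\in V_1$.}
\end{equation}

It remains to show that $\eta(h)=c\cdot h(0)$, where $c=\eta(1)$. Fix $\lambda_0\notin E$ and put $g=e_{\lambda_0,0}$. Let $S'=S_g$ if $c=0$, and let $S'$ be the symmetric difference of $S_g$ and $\{0\}$ if $c=1$. Then
\[
\sum_{z\in S'}h(z)=\eta(h)+c\cdot h(0)\qquad\text{for all }h\in V_1,
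\]
and $|\Odd_\lambda(S')|\le s+1$ for all $\lambda$ by \eqref{eq:sparse}. For $\lambda\notin E$ and any $v$, two applications of \eqref{eq:eta} give
\[
\eta(e_{\lambda,v})=\xi(e_{\lambda,0}\,e_{\lambda,v})=e_{\lambda,v}(0)\cdot\xi(e_{\lambda,0})=c\cdot e_{\lambda,v}(0).
\]
So $\Odd_\lambda(S')$ is empty for every $\lambda\notin E$, and there are more than $rs$ such $\lambda$. By Lemma~\ref{lem:sparse}(b), applied with $s+1$ in place of $s$, it is empty for all $\lambda$. Thus $\eta(h)=c\cdot h(0)$ for every $h=e_{\lambda,v}$, and these functions span $V_1$.
\end{proof}

\section{Number-on-forehead communication vs.\ covers}
\label{sec:nof}

Theorem~\ref{thm:main} follows from this more precise statement.

\begin{theorem}
\label{thm:precise}
Let $d$ be sufficiently large, let $k\ge3$, and suppose that $T=2^{k-2}$ is at most $\sqrt d$. There is a total $k$-party function $F$, with $O(d^{46})$ bits on each forehead, such that
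\[
C(F)\le64d^2,\qquad R(F)=\Omega\Bigl(\frac{d}{T\log d}\Bigr),\qquad\log\chi(F)=\Omega\Bigl(\frac dT\Bigr).
\]
\end{theorem}

\paragraph{The function.}
Set
\[
m=(2d-1)^2,\qquad r=(m+2)T+d,\qquad q=\text{the least power of $2$ exceeding }3rd^3+rT,
\]
and let $Z$ and $V_a$ be as in Definition~\ref{def:tables}. The foreheads of players $1$ and $2$ carry
\[
x=(\alpha_j,\rho_j)_{j\in[2m]}\in(V_2\times V_4)^{2m}\qquad\text{and}\qquad y=(\beta_j,\tau_j)_{j\in[2m]}\in(V_2\times V_4)^{2m}.
\]
For $3\le i\le k$, the forehead of player $i$ carries $z_i\in Z$. We write $z=z_3+\dots+z_k$. The pair $(x,y)$ defines a map $u=(u_1,\dots,u_{2m}):Z\to\B^{2m}$ by
\begin{equation}
\label{eq:u}
u_j=\alpha_j\beta_j+\rho_j+\tau_j .
\end{equation}
Call $(x,y)$ \emph{legal} if $u(w)\in P$ for every $w\in Z$. We define
\[
F(x,y,z_3,\dots,z_k)=1\quad\iff\quad(x,y)\text{ is legal and }u(z)\in P_1 .
\]
We have $r=O(d^{5/2})$ and $q=O(d^{11/2})$. Hence $x$ and $y$ can each be written with $2m(q^4+q^8)=O(d^{46})$ bits, and each $z_i$ with $r\log q$ bits.

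\paragraph{The cover.}
Fix $j\in[2m]$ and bits $a,b,a',b'$ with $ab+a'+b'=1$ in $\F_2$. Consider the inputs such that
\[
(x,y)\text{ is legal},\qquad(\alpha_j(z),\rho_j(z))=(a,a'),\qquad(\beta_j(z),\tau_j(z))=(b,b').
\]
The three conditions do not depend on $z_3$, on $y$, and on $x$, respectively, so they define a cylinder intersection. On this set $u(z)\in P$ and $u_j(z)=1$. So $F$ is identically $1$ on it if $j\le m$, and identically $0$ if $j>m$. There are $16m$ such sets. They cover all inputs with $(x,y)$ legal, because $0^{2m}\notin P$. The remaining inputs form one more cylinder intersection, on which $F=0$. Therefore $C(F)\le16m+1\le64d^2$.

\paragraph{The input distribution.}
Choose $\sigma,U_1,\dots,U_{m-1}\in V_1$ uniformly and independently. Put $U_m=1+U_1+\dots+U_{m-1}$ and
\begin{equation}
\label{eq:param}
u=\bigl(\sigma U_1,\dots,\sigma U_m,\ (1+\sigma)U_1,\dots,(1+\sigma)U_m\bigr).
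\end{equation}
For each $w\in Z$, the vector $u(w)$ lies in $P$. More precisely, \eqref{eq:param} is a bijection from the $2^m$ values of $(\sigma(w),U_1(w),\dots,U_{m-1}(w))$ onto $P$.

Choose all $\alpha_j$, $\beta_j$, $\rho_j$, and $z_i$ uniformly, independently of each other and of $u$. Finally, let $\tau_j=u_j+\alpha_j\beta_j+\rho_j\in V_4$. Then \eqref{eq:u} holds and $(x,y)$ is always legal. In the rest of this section, expectations refer to this distribution.

\paragraph{Resampling one entry.}
Let $w\in Z$, and let $g\in V_1$ satisfy $g(w)=1$. Choose independent uniform bits $b,b_1,\dots,b_{m-1}$, and put $b_m=b_1+\dots+b_{m-1}$. Let $u'$ be obtained from \eqref{eq:param} by replacing $\sigma$ with $\sigma+bg$ and each $U_j$ with $U_j+b_jg$. We call this \emph{resampling along $g$}. It has three properties.
\begin{enumerate}[label=(R\arabic*),noitemsep]
\item The map $u'$ has the same distribution as $u$.
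\item For fixed $\sigma,U_1,\dots,U_m$, the vector $u'(w)$ is uniform on $P$.
\item For each $j\in[2m]$ we have $u'_j=u_j+gh_j$ for some $h_j\in V_1$. In particular, $u'$ agrees with $u$ wherever $g=0$, and $h_j(w)=u'_j(w)+u_j(w)$.
\end{enumerate}
The first two are immediate. For the third, $g^2=g$ gives $(\sigma+bg)(U_j+b_jg)=\sigma U_j+g\,(b_j\sigma+bU_j+bb_j)$, and the same identity holds with $1+\sigma$ in place of $\sigma$.

Let $\psi$ be the function from Lemma~\ref{lem:dual}, and put $\omega=2^m\psi$. Then $|\omega|\le2^m$, and the average of $\omega h$ over $P$ equals $\sum_P\psi h$ for every $h:P\to\R$. For a tuple $\xi=(\xi_j)_{j\in[2m]}$ of linear functionals on $V_4$, we write $\xi(u)=\sum_j\xi_j(u_j)$ and $\rk(\xi)=\sum_j\rk(\xi_j)$.

\begin{lemma}
\label{lem:vanish}
Let $w_1,\dots,w_T\in Z$ be distinct, and let $W(u)=\prod_{t=1}^T\omega(u(w_t))$. Then
\begin{enumerate}[label=(\alph*),noitemsep]
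\item the vectors $u(w_1),\dots,u(w_T)$ are independent and uniform on $P$, and so $\E|W(u)|=1$;
\item $\E\bigl[W(u)(-1)^{\xi(u)}\bigr]=0$ whenever $\rk(\xi)<d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two distinct members of $Z$ agree at fewer than $r$ points of $\F_q$. So for each $t$, all but fewer than $rT$ values of $\lambda$ \emph{isolate} $w_t$, meaning that $e_{\lambda,w_t(\lambda)}$ vanishes at the other $T-1$ points.

(a) Since $q>rT$, some $\lambda$ isolates $w_t$. Resampling along $e_{\lambda,w_t(\lambda)}$ shows that $u(w_t)$ is uniform on $P$ and independent of the other $T-1$ vectors.

(b) Write $w=w_1$ and $s_j=\rk(\xi_j)$, so that $\sum_js_j<d$. Since $q>3rd^3$, Lemma~\ref{lem:local} applies to each $\xi_j$ at the point $w$. It gives bits $c_j$ and sets $E_j$. Fewer than $d$ of the $s_j$ are nonzero, so $c=(c_j)_j$ has fewer than $d$ ones. Also $\sum_j|E_j|\le2r\sum_js_j^3\le2rd^3$. By the choice of $q$, some $\lambda$ outside all the $E_j$ isolates $w$.

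Resample along $g=e_{\lambda,w(\lambda)}$. By (R3) and Lemma~\ref{lem:local},
\[
\xi_j(u'_j)=\xi_j(u_j)+c_jh_j(w)=\xi_j(u_j)+c_ju_j(w)+c_ju'_j(w).
\]
Since $u'(w_t)=u(w_t)$ for $t\ge2$, it follows that
\[
W(u')(-1)^{\xi(u')}=K\cdot\omega(u'(w))\,(-1)^{\langle c,u'(w)\rangle},
\]
where $K$ depends only on $u$. By (R2), the average of the right side over the resampling bits is $K\sum_{v\in P}\psi(v)(-1)^{\langle c,v\rangle}$. This is $0$ by Lemma~\ref{lem:dual}(b). The claim now follows from (R1).
\end{proof}

We next bound the correlation with rectangles in $(x,y)$.

\begin{lemma}
\label{lem:rect}
Let $W$ be as in Lemma~\ref{lem:vanish}. For all functions $f$ and $f'$ with values in $\B$,
\[
\bigl|\E[W(u)f(x)f'(y)]\bigr|\le2^{-d/2}.
\]
\end{lemma}
\begin{proof}
Write $x=(\alpha,\rho)$ and $y=(\beta,\tau)$. Expand both functions in the characters of $V_4^{2m}$:
\[
f(\alpha,\rho)=\sum_\xi f_\xi(\alpha)(-1)^{\xi(\rho)},\qquad
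f'(\beta,\tau)=\sum_\xi f'_\xi(\beta)(-1)^{\xi(\tau)}.
\]
By Parseval's identity, $\sum_\xi\|f_\xi\|_2^2\le1$ and $\sum_\xi\|f'_\xi\|_2^2\le1$. Substitute $\tau_j=u_j+\alpha_j\beta_j+\rho_j$ and average over $\rho$. Only the terms with the same $\xi$ in both expansions survive. Since $u$ is independent of $(\alpha,\beta)$,
\[
\E[W(u)f(x)f'(y)]=\sum_\xi\E\bigl[W(u)(-1)^{\xi(u)}\bigr]\cdot\E_{\alpha,\beta}\Bigl[f_\xi(\alpha)f'_\xi(\beta)(-1)^{\sum_j\xi_j(\alpha_j\beta_j)}\Bigr].
\]
By Lemma~\ref{lem:vanish}, the first factor is $0$ if $\rk(\xi)<d$, and it is always at most $1$ in absolute value. The bilinear form in the second factor has rank $\rk(\xi)$. So by Lemma~\ref{lem:lindsey} and the Cauchy--Schwarz inequality, the whole sum is at most
\[
2^{-d/2}\sum_\xi\|f_\xi\|_2\,\|f'_\xi\|_2\le2^{-d/2}
\]
in absolute value.
\end{proof}

\begin{lemma}
\label{lem:disc}
Every cylinder intersection $\phi$ satisfies $\bigl|\E[\omega(u(z))\,\phi]\bigr|\le2^{-(d/2-1)/T}$.
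\end{lemma}
\begin{proof}
Write $\phi=\phi_1\cdots\phi_k$, and let $G=\omega(u(z))\,\phi_1\phi_2$. For each fixed $(x,y)$, apply Lemma~\ref{lem:cs} to the $k-2$ variables $z_3,\dots,z_k$. Then average over $(x,y)$ using Jensen's inequality. We obtain
\begin{equation}
\label{eq:cube}
\bigl|\E[\omega(u(z))\,\phi]\bigr|^T\le\E_{z^0,z^1}\ \E_{x,y}\ \prod_{\eps}G(x,y,z_3^{\eps_3},\dots,z_k^{\eps_k}),
\end{equation}
where $z^0,z^1\in Z^{k-2}$ are uniform and $\eps=(\eps_3,\dots,\eps_k)$ ranges over $\B^{k-2}$.

Fix $z^0$ and $z^1$, and put $w_\eps=\sum_iz_i^{\eps_i}$. The $T$ copies of $\phi_2$ multiply to a Boolean function $f(x)$, and the $T$ copies of $\phi_1$ multiply to a Boolean function $f'(y)$. So the product in \eqref{eq:cube} equals $f(x)f'(y)\prod_\eps\omega(u(w_\eps))$. If the $T$ points $w_\eps$ are distinct, its expectation is at most $2^{-d/2}$ by Lemma~\ref{lem:rect}. In any case it is at most $2^{mT}$.

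Any two of the points coincide with probability $q^{-r}\le2^{-r}$. By the choice of $r$, the right side of \eqref{eq:cube} is therefore at most
\[
2^{-d/2}+T^2\,2^{-r}\,2^{mT}\le2^{-d/2}+2^{-d}\le2^{1-d/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
The input length and the cover were bounded above. For an input with $(x,y)$ legal, let $\Psi$ be its probability under our distribution multiplied by $\omega(u(z))$. Let $\Psi=0$ on all other inputs. The vector $u(z)$ is uniform on $P$, so Lemma~\ref{lem:dual}(a) gives
\[
\sum|\Psi|=1\qquad\text{and}\qquad\sum\Psi F=\sum_{v\in P_1}\psi(v)\ge\frac1{4d}.
\]
By Lemma~\ref{lem:disc}, we can apply Lemma~\ref{lem:gd} with $\gamma=1/(4d)$ and $\Delta=2^{-(d/2-1)/T}$. Since $d/T\ge\sqrt d$,
\[
\log\frac{\gamma}{2\Delta}=\frac{d/2-1}{T}-\log(8d)=\Omega\Bigl(\frac dT\Bigr).
\]
Both lower bounds follow.
\end{proof}

Given $n$ and $k\le\frac1{100}\log n$, take $d=\lfloor n^{1/50}\rfloor$. For large $n$ we have $T\le n^{1/100}/4\le\sqrt d$, and each input fits into $n$ bits. Encoding the inputs redundantly and padding them to exactly $n$ bits changes none of $C$, $R$, and $\chi$. Theorem~\ref{thm:precise} then gives $C(F)\le n$ and shows that $R(F)$ and $\log\chi(F)$ are $\Omega(n^{1/100}/\log n)$. This proves the main theorem.

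\mainthm*

\section{Decision tree size vs.\ covers and partitions}
\label{sec:size}

\sizethm*

\begin{proof}
Fix a cover of $\B^n$ by $N$ monochromatic subcubes. We may assume that $f$ is not constant, so that $K=\ln N$ is positive. Given a partial assignment, call a subcube of the cover \emph{alive} if it is consistent with the assignment. Let $n_0$ and $n_1$ be the numbers of alive subcubes on which $f$ is $0$ and $1$. If either number is zero, then the restricted function is constant and one leaf suffices. We show, by induction on the number of free variables, that otherwise it has a decision tree with at most $N^2(n_0n_1)^K$ leaves. The theorem is the case of the empty assignment.

For a free variable $x_i$ and a bit $b$, let $\kappa_i(b)\in[0,2]$ be the fraction of alive $0$-subcubes that are inconsistent with $x_i=b$, plus the fraction of alive $1$-subcubes that are inconsistent with it. We claim that some free variable satisfies
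\begin{equation}
\label{eq:kraft}
e^{-K\kappa_i(0)}+e^{-K\kappa_i(1)}\le1 .
\end{equation}
Suppose not. Then for each free variable there is a probability distribution $\nu_i$ on $\B$ with $\nu_i(b)<e^{-K\kappa_i(b)}$ for both values of $b$. Let $\nu$ be the product of the $\nu_i$. The alive subcubes cover the restricted cube, so one of them, say $A$, has $\nu(A)\ge1/N$.

Let $L$ be the set of pairs $(i,b)$ such that $x_i$ is free and $A$ fixes $x_i=b$. Every alive subcube with the opposite value of $f$ is disjoint from $A$, and so is inconsistent with some pair in $L$. Hence $L$ is nonempty and $\sum_{(i,b)\in L}\kappa_i(b)\ge1$. But then
\[
\nu(A)=\prod_{(i,b)\in L}\nu_i(b)<e^{-K}=1/N,
\]
a contradiction. This proves the claim.

Query a variable $x_i$ that satisfies \eqref{eq:kraft}. The answer $b$ multiplies $n_0n_1$ by a factor of at most $e^{-\kappa_i(b)}$. If the product is still positive, then by induction this branch needs at most
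\[
N^2(n_0n_1)^K\,e^{-K\kappa_i(b)}
\]
leaves. If the product is zero, the branch needs one leaf. This obeys the same bound, because $N^2e^{-2K}=1$. Adding the bounds for the two branches and using \eqref{eq:kraft} completes the induction.
\end{proof}

By \cite{JRSW99}, the bound $\log\size(f)=O(\log^2N(f))$ is optimal up to the constant. The exponent $2$ remains optimal if the cover is required to be a partition. Indeed, Kothari \cite{Kot15} gives functions of decision tree depth $d^{2-o(1)}$ whose domain can be partitioned into at most $2^d$ monochromatic subcubes, each fixing at most $d$ variables. Replace every variable by the parity of two new variables. The new function has a partition into at most $4^d$ monochromatic subcubes. It needs $2^{d^{2-o(1)}}$ leaves, because an adversary for the original function can allow either answer to the first query in each pair.

\end{document}
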